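\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{master}{Master}[section]
\newtheorem{prop}[master]{Proposition}
\newtheorem{thm}[master]{Theorem}
\newtheorem{fact}[master]{Fact}
\newtheorem{lem}[master]{Lemma}
\newtheorem{cor}[master]{Corollary}
\newtheorem{question}[master]{Question}
\theoremstyle{definition}
\newtheorem{defin}[master]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[master]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[Generic unitary representations]{Infinite groups with a generic unitary representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite countable groups with a generic unitary representation, i.e., a representation on the separable infinite-dimensional Hilbert space whose conjugacy class is comeager. This answers a question of Kechris and settles the case left open by Doucha and Malicki in their study of generic representations in metric structures. We obtain both finitely generated examples with property (T) and an example without property (T). None of them has a non-trivial finite-dimensional irreducible representation. The generic representation is a direct sum of quasi-regular representations associated with malnormal Kazhdan subgroups. The main tool is a random quotient of a hyperbolic group, taken close to the critical density, that controls norms in the full group C*-algebra while preserving a given subgroup.
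\end{abstract}
\maketitle

\section*{Introduction}

The homomorphisms from a countable group $\Gamma$ to a Polish group $G$ form a Polish space $\Rep(\Gamma,G)$, on which $G$ acts by conjugation. A homomorphism is \emph{generic} if its conjugacy class is comeager. When $G$ is the automorphism group of a countable structure, generic homomorphisms often exist. Glasner, Kitroser and Melleray \cite{GKM} characterized the groups that have one for $G=S_\infty$, and Doucha and Malicki \cite{DM} found them for several Fra\"\i ss\'e limits. Metric structures behave differently. By \cite{DM} and earlier work of Melleray discussed there, no infinite group has a generic representation on the Urysohn space, the Urysohn sphere or the Gurarij space. The case singled out as open in \cite{DM} is that of the separable infinite-dimensional Hilbert space $\Hil$.

The question whether an infinite countable group can have a generic unitary representation goes back to Kechris \cite[Appendix H]{Ke}; see also \cite{DMV}. Kerr, Li and Pichot \cite[Theorem 2.5]{KLP} proved that $\Gamma$ has one exactly when the isolated points are dense in the unitary dual $\hat\Gamma$. Finite-dimensional irreducible representations of Kazhdan groups are isolated \cite{Wa}, so it would suffice to find an infinite Kazhdan group whose full C*-algebra is residually finite-dimensional. This is the route proposed in \cite{DM,DMV}, and it leads to a well-known open problem (\cite[Question 7.10]{BHV}, \cite[Question 6.5]{LS}). It was also stated in \cite{DMV} that these two conditions on $\Gamma$ are necessary.

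We answer the question of Kechris affirmatively, using infinite-dimensional isolated points. For every $n\in\{2,3,\dots,\infty\}$ we construct (Theorem \ref{thm:main}) a torsion-free group $\Gamma$ that is the union of a chain $H_1<H_2<\cdots$ of $n$ infinite malnormal Kazhdan subgroups, such that the representation
\[ \bigoplus_j \ell^2(\Gamma/H_j)^{\oplus\infty} \]
is generic. The representations $\ell^2(\Gamma/H_j)$ are exactly the isolated points of $\hat\Gamma$. For finite $n$, the group $\Gamma=H_n$ is finitely generated and has property (T). For $n=\infty$ it does not have property (T). In no case is $C^*(\Gamma)$ residually finite-dimensional, so neither of the two conditions above is necessary (Corollary \ref{cor:main}). We do not decide whether an infinite Kazhdan group can have a residually finite-dimensional full C*-algebra.

For a malnormal Kazhdan subgroup $H$, the Kazhdan projection of $H$ acts on $\ell^2(\Gamma/H)$ with rank one. Such representations were studied by Bekka and Kalantar \cite{BK}. The difficulty is to eliminate all the representations that are not weakly contained in a sum of these, without destroying the subgroups themselves. We do it one inequality at a time. Given $y\in\Com[G]$, where $G$ is a hyperbolic Kazhdan group, and a malnormal quasiconvex subgroup $H$ such that $|y|$ has norm less than $1$ on $\ell^2(G/H)$, we find (Theorem \ref{thm:test}) a hyperbolic quotient that preserves $H$ and in which $y$ has norm at most $1$ in every representation without invariant vectors. The new relations identify a high power of $y$ with a signed sum of words in a free group whose norm is small in every representation. Such sums come from Hadamard matrices, as in the examples of Bohnenblust and Hille \cite{BH}. We then show (Proposition \ref{prop:transfer}) that inequalities of this kind are transitive along a chain of subgroups, and pass to a direct limit.

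The relations are chosen at random, at a density so close to the critical one that small cancellation theory does not apply. Our analysis of them (Theorem \ref{thm:random}) borrows the counting of diagrams, including the ordering of relators by multiplicity, from Ollivier \cite{Ol}, and the use of contiguity bands from Olshanskii \cite{Olsh}. The metric in which we count is a discretization of the Green metric \cite{BHM}.

\section*{Terminology and basic facts}

All representations are unitary. We write $\lambda_{G/H}$ for the representation of $G$ on $\ell^2(G/H)$, and $\lambda_G$ for the regular representation. A representation is \emph{tempered} if it is weakly contained in $\lambda_G$. Elements of $\Com[G]$ are viewed as functions on $G$, multiplied by convolution, and $|f|$ is the pointwise absolute value. We put
\[ \|f\|_{G/H}=\|\lambda_{G/H}(|f|)\|. \]
This norm is submultiplicative and monotone in $|f|$, and $\|f\|_{G/1}\leq\|f\|_{G/H}$. A representation $\pi$ is \emph{dominated by $G/H$} if $\|\pi(f)\|\leq\|f\|_{G/H}$ for all $f\in\Com[G]$.

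For a Kazhdan subgroup $H\leq G$, the \emph{Kazhdan projection} $p_H\in C^*(G)$ acts in every representation as the projection onto the $H$-fixed vectors. It is the norm limit of $\mu^t$, where $\mu$ is the uniform measure on a finite symmetric generating set of $H$ containing $1$.

A subgroup $H\leq G$ is \emph{malnormal} if $H\cap gHg^{-1}=1$ for all $g\notin H$.

\begin{fact}\label{fact:malnormal}
Let $H$ be an infinite malnormal subgroup of $G$, and let $E\leq G$ be infinite. The space of $E$-fixed vectors in $\ell^2(G/H)$ is $\Com\delta_H$ if $E\leq H$, and is zero if $E$ properly contains $H$. The representation $\lambda_{G/H}$ is irreducible. If $H\neq G$, it is infinite-dimensional and weakly contains $\lambda_G$.
\end{fact}
\begin{proof}
The group $H$ acts freely off the base point of $G/H$, and $\delta_H$ is cyclic. This gives everything except the weak containment. For that, note that a non-trivial element fixes at most one point, so for every finite subset of $G\setminus\{1\}$ some point is moved by all of its elements.
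\end{proof}

For a finite symmetric generating set $S$ of $G$, we write $|g|_S$ for the word length and $B_n$ for the ball of radius $n$. Hyperbolic groups have the rapid decay property \cite{dlH}: $\|f\|_{G/1}\leq C(m+1)^2\|f\|_2$ for $f$ supported in $B_m$. Applying this to the powers of $f^*f$ gives the following.

\begin{fact}\label{fact:RD}
A representation of a hyperbolic group $G$ that is dominated by $G/1$ is tempered.
\end{fact}

We call a group \emph{admissible} if it is infinite, hyperbolic, Kazhdan, and the fundamental group of an aspherical $2$-complex. Such groups are torsion-free. Random groups in the triangular model at densities between $1/3$ and $1/2$ are admissible \cite{Zu,KK,Ol2}. A subgroup of an admissible group is \emph{peripheral} if it is proper, malnormal and quasiconvex; the trivial subgroup is allowed. An epimorphism $G\to G'$ is \emph{two-dimensional} if it is induced by the inclusion of a $K(G,1)$ in a $K(G',1)$ obtained by attaching cells of dimension at most $2$. This does not depend on the choice of the $K(G,1)$.

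\begin{lem}\label{lem:filling}
Let $G$ be admissible, $H\neq1$ peripheral, and $F\subseteq G$ finite. There is a finite $F'\subseteq H$ with the following property. Let $H\to H'$ be a two-dimensional epimorphism onto a non-trivial hyperbolic group, injective on $F'$, with kernel $N$. Then $G'=G/\ncl N$ is admissible, $H'$ embeds in it as a peripheral subgroup, and $G\to G'$ is two-dimensional and injective on $F$.
\end{lem}
\begin{proof}
The group $G$ is hyperbolic relative to $H$ \cite{Bo}. By the Dehn filling theorem \cite[Theorem 1.1]{Os1}, if $F'$ is large enough, then $H'$ embeds in $G'$, the group $G'$ is hyperbolic relative to $H'$, and $G\to G'$ is injective on $F$. Hence $G'$ is hyperbolic, and $H'$ is quasiconvex and almost malnormal. By the Cohen--Lyndon theorem of Sun \cite{Su}, for $F'$ large enough $\ncl N$ is the free product of the groups $tNt^{-1}$, where $t$ runs over a suitable left transversal of $H\ncl N$.

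Take the cells that turn a $K(H,1)$ into a $K(H',1)$, and attach them to a $K(G,1)$ along a map inducing $H\leq G$. Up to homotopy, the universal cover of the result is a $K(\ncl N,1)$ with contractible spaces glued along the $K(tNt^{-1},1)$. It is acyclic by the Mayer--Vietoris sequence (compare \cite{PS}). So $G\to G'$ is two-dimensional, $G'$ is admissible, and $H'$ is malnormal. If $H'=G'$, the transversal has one element, so $N$ is normal in $G$. Malnormality of $H$ then gives $N=1$, and hence $H=G$, a contradiction.
\end{proof}

\begin{lem}\label{lem:embed}
Every admissible group is a peripheral subgroup of an admissible group.
\end{lem}
\begin{proof}
Let $H'$ be admissible. For some $d$, it has generating $d$-tuples of arbitrarily large girth \cite[Theorem 2]{OS}. Any admissible group contains a peripheral free subgroup $H$ of rank $d$ \cite[Theorem 6.14]{DGO}. Every epimorphism $H\to H'$ is two-dimensional, as one sees from the mapping cylinder of a map defined on a rose. Now apply Lemma \ref{lem:filling}.
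\end{proof}

We use three further results.

\begin{fact}[Ancona \cite{An}; see also {\cite[Section 2]{Go}}]\label{fact:Ancona}
Let $G$ be a non-elementary hyperbolic group with a finite symmetric generating set $S_0$. Let $Z\in\Com[G]$ be non-negative and symmetric, positive on $S_0$, with $\|\lambda_G(Z)\|<1\leq\sum_gZ(g)$. Put $U=\sum_{k\geq0}Z^k$. There is $C$ such that $U(gg')\leq CU(g)U(g')$ whenever $|gg'|_{S_0}=|g|_{S_0}+|g'|_{S_0}$.
\end{fact}

\begin{fact}[Mineyev {\cite[Theorem 10]{Mi1}, \cite[Theorem 7]{Mi2}}]\label{fact:Mineyev}
On the Cayley graph of a hyperbolic group there is an equivariant antisymmetric family of rational $1$-chains $q(x,y)$, with $\partial q(x,y)=y-x$, such that $\|q(x,y)+q(y,z)+q(z,x)\|_1$ is bounded. A finitely presented group is hyperbolic if and only if, for some $C$, every loop of length $n$ in its Cayley complex bounds a rational $2$-chain of $\ell^1$-norm at most $Cn$.
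\end{fact}

\begin{fact}[Lipton and Tarjan \cite{LT}]\label{fact:LT}
There is an absolute constant $C_0$ such that, for every $K\geq1$, from every planar graph with $k$ vertices one can delete at most $C_0k/\sqrt K$ vertices so that each remaining component has at most $K$ vertices.
\end{fact}

\section{Random quotients of hyperbolic groups}

The aim of this section is the following theorem. Note that $\varepsilon$ does not depend on the group.

\begin{thm}\label{thm:random}
For every integer $r\geq2$ there is $\varepsilon\in(0,1/4)$ with the following property. Let $G$ be admissible, $H$ peripheral, and $F\subseteq G$ finite. Suppose that a generating set $S$ and constants $h,C>0$ satisfy
\begin{equation}\label{eq:growth}
|B_n|\leq e^{hn},\qquad |H\cap B_n|\leq Ce^{hn/2}\qquad\text{for all }n.
\end{equation}
Let $M$ be a sufficiently large power of $2$, put $N=M^{r+1}$, and let $g_1,\dots,g_N\in G$ satisfy
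\begin{equation}\label{eq:mult}
|\{j:g_j=g\}|\leq N^{1/2+\varepsilon}e^{-h|g|_S/2}\qquad\text{for all }g\in G.
\end{equation}
Then there is a two-dimensional epimorphism of $G$ onto an admissible group $G'$, injective on $F\cup H$, such that the image of $H$ is peripheral and every representation $\pi$ of $G'$ satisfies
\begin{equation}\label{eq:norm}
\Big\|\sum_{j\leq N/2}\pi(g_j)-\sum_{j>N/2}\pi(g_j)\Big\|\leq MN^{1/2}.
\end{equation}
\end{thm}

\subsection{Bands}
Let $G$ be hyperbolic, and let $X$ be a $K(G,1)$ in which every $s\in S$ is represented by a loop at the base point. Consider a compact connected planar surface $\Sigma$ with a map to $X$. Suppose that $\partial\Sigma$ is divided into \emph{sides}, each mapped to a geodesic word, whose letters divide it into edges. We regard each vertex as a short arc mapped to the base point, so that disjoint arcs may end at the same vertex. An arc in $\Sigma$ between two vertices represents an element of $G$, and we call the length of this element the \emph{size} of the arc.

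A \emph{$D$-band} is an embedded rectangle that meets $\partial\Sigma$ in two opposite \emph{segments}. These are subpaths of sides with the same number of edges, and opposite vertices are joined within the rectangle by arcs of size at most $D$.

\begin{lem}\label{lem:bands}
There is $D=D(G,S)$ such that, if $\partial\Sigma$ has $n$ sides and at least one on each component, then there are at most $Dn$ disjoint $D$-bands whose segments contain all but at most $Dn$ edges of $\partial\Sigma$.
\end{lem}
\begin{proof}
Fix a presentation on $S$ with relators of length at most $q$, for which a loop of length $l$ has area at most $Al$. Put $w=2Aq^2$ and $D_0=2w+q$.

First consider a loop in the Cayley graph that consists of geodesics $\tau_i$ of total length $T$, pairwise at distance more than $D_0$, and of $E$ further edges. We claim that $T\leq3E$. Let $f_i$ be the distance to the initial vertex of $\tau_i$, let $u_i(x)=\max(0,w-d(x,\tau_i))$, and define a $1$-cochain by
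\[ \alpha(x,y)=\sum_i\tfrac12\big(u_i(x)+u_i(y)\big)\big(f_i(y)-f_i(x)\big). \]
A relator loop meets the support of at most one $u_i$. Since $u_i$ and $f_i$ are $1$-Lipschitz, the sum of $\alpha$ around it is at most $q^2$ in absolute value. Also $|\alpha|\leq w$, and $\alpha=w$ along each $\tau_i$. Thus $wT-wE\leq Aq^2(T+E)$, which proves the claim.

Now let $\Sigma$ be a disc. A \emph{chord} is an arc of size at most $D_0$ between interior vertices of two different sides. Take a maximal family of disjoint chords with distinct endpoints. By planarity they join at most $2n$ pairs of sides. The chords joining a given pair span a rectangle, possibly degenerate, and these rectangles are disjoint. The boundaries of the complementary regions consist of at most $4n$ chords and $5n$ subpaths of sides in total. Within one region, the subpaths lie on different sides. Remove the first and last edge of each of them. By maximality, what remains lifts to geodesics that are pairwise at distance more than $D_0$. By the claim, only $O(n)$ edges lie outside the rectangles. Geodesic quadrilaterals are thin, so each rectangle becomes a $D_1$-band, with $D_1$ constant, after boundedly many edges are trimmed from it.

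In general, cut $\Sigma$ into a disc along disjoint arcs between vertices, of minimal total size. These cuts form a tree on the set of boundary components. After a homotopy they are mapped to geodesic words, and the disc has at most $5n$ sides, so the previous case applies to it. Suppose that a band has one segment on $\partial\Sigma$ and the other on a cut $\tau$. Join the middle of the latter segment to $\partial\Sigma$ by an arc $\gamma$ of size at most $D_1$. One of the two parts of $\tau$, together with $\gamma$, can replace $\tau$ in the tree. By minimality, the segment has length at most $2D_1+2$. So we may discard all bands with a segment on a cut, and lose only $O(n)$ edges of $\partial\Sigma$.
\end{proof}

\subsection{The random presentation}
Given $r$, choose $K\geq1$ and $\varepsilon>0$ so that
\begin{equation}\label{eq:K}
3(r+1)C_0K^{-1/2}\leq\tfrac1{24}K^{-1/4},\qquad 2\varepsilon(r+1)=\tfrac1{24}K^{-1/4}.
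\end{equation}
Fix the remaining data of Theorem \ref{thm:random}, and put $m=\log M$. Asymptotic notation refers to $M\to\infty$, uniformly in $g_1,\dots,g_N$. By \eqref{eq:mult}, every $g_j$ has length at most $L=2(r+1)m/h$.

An \emph{index} is a tuple $i=(i_0,\dots,i_r)\in\{1,\dots,M\}^{r+1}$, and $i_0$ is its \emph{class}. Let $W$ be an $M\times M$ Hadamard matrix, so that its entries are $\pm1$ and $\|W\|=\sqrt M$. Put
\[ \sgn(i)=(-1)^{i_0}W(i_1,i_2)W(i_2,i_3)\cdots W(i_{r-1},i_r). \]
Exactly half of the indices are positive. Choose uniformly at random a bijection from the indices to $\{1,\dots,N\}$ that sends the positive ones to $\{1,\dots,N/2\}$. If $i$ is sent to $j$, let $a(i)$ be the shortlex geodesic word for $g_j$.

Let $X$ be an aspherical $2$-complex with fundamental group $G$. For each class $c$, add a graph with vertices $v_0,\dots,v_r$, where $v_0=v_r$ is the base point and the others are new, and with $M$ edges $z(c,t,1),\dots,z(c,t,M)$ from $v_{t-1}$ to $v_t$ for each \emph{level} $t=1,\dots,r$. The resulting complex $X_1$ is aspherical, and $G_1=\pi_1(X_1)$ is the free product of $G$ and a free group of finite rank. For every index $i$, attach a $2$-cell imposing the relation
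\[ z(i_0,1,i_1)\,z(i_0,2,i_2)\cdots z(i_0,r,i_r)=a(i). \]
Call the result $X_2$, and put $G'=\pi_1(X_2)$. The loops on the left generate the free factor, so $G\to G'$ is onto.

Inequality \eqref{eq:norm} holds for every choice of the bijection. Indeed, after we collapse a maximal tree, a representation $\pi$ of $G'$ assigns a unitary to each new edge. Let $V_{c,t}$ be the diagonal $M\times M$ matrix formed by the unitaries of class $c$ and level $t$, and let $\mathbf 1$ be a column of identity operators. Then
\[ \sum_{i_0=c}\sgn(i)\pi(a(i))=(-1)^c\,\mathbf 1^*V_{c,1}WV_{c,2}W\cdots WV_{c,r}\mathbf 1. \]
This has norm at most $M^{(r+1)/2}=N^{1/2}$, and there are $M$ classes.

It remains to show that $G'$ has the other properties for a typical bijection. Put $b=\lceil\sqrt m\rceil$. Divide each word $a(i)$ into consecutive \emph{cells} of length $b$ and a shorter remainder. Fix a large constant $D'$, depending only on $G,H,S$; the proof of Lemma \ref{lem:faces} will show how large. Given a sequence $i^1,\dots,i^n$ of distinct indices, we use the following terms.
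\begin{itemize}
\item The coordinate $t\in\{0,\dots,r\}$ of $i^s$ is \emph{old} if some earlier index agrees with $i^s$ in the coordinates $0$ and $t$. Otherwise it is \emph{new}.
\item A cell of $a(i^s)$ is \emph{old} if it represents an element of $B_{D'}v^{\pm1}B_{D'}$, where $v$ is a subword of an earlier word, or of the part of $a(i^s)$ preceding the cell. A cell is \emph{new} if it is not old and does not lie in $B_{D'}HB_{D'}$. The remaining cells are \emph{neutral}.
\end{itemize}
Let $\kappa_s$ be the number of new coordinates of $i^s$ minus the number of old ones. Let $\chi_s$ be the number of new cells of $a(i^s)$ minus the number of old ones. Put
\[ e_s=\tfrac m2\kappa_s+\tfrac{hb}2\chi_s+2\varepsilon(r+1)m. \]

\begin{lem}\label{lem:count}
With probability tending to $1$, we have $e_1+\dots+e_n\geq0$ for every sequence of $n\leq K$ distinct indices.
\end{lem}
\begin{proof}
The \emph{pattern} of a sequence records its length, the number of cells of each word, and the types of all coordinates and cells. There are $O(\sqrt m)$ cells, so there are $e^{o(m)}$ patterns. Fix one of them.

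An old coordinate has at most $K$ possible values. So the number of sequences whose coordinates have the prescribed types is $O\big(\prod_sN^{1/2}M^{\kappa_s/2}\big)$. For each such sequence and any $x_1,\dots,x_n\in G$, the probability that $a(i^s)$ represents $x_s$ for all $s$ is, by \eqref{eq:mult}, at most
\[ \prod_s4N^{-1/2+\varepsilon}e^{-h|x_s|_S/2}. \]
We sum this over the tuples $(x_s)$ whose cells have the prescribed types, choosing the cells in order. Subwords of shortlex words are shortlex, so a cell is determined by the element it represents. By \eqref{eq:growth}, there are at most $e^{hb}$ choices for a new cell or a remainder, and $O(e^{hb/2})$ choices for a neutral cell. There are $O(L^2)$ choices for an old cell. Each cell contributes a factor $e^{-hb/2}$ to the product above. Hence the expected number of sequences with our pattern is at most
\[ e^{o(m)}\prod_sM^{\kappa_s/2}N^{\varepsilon}e^{hb\chi_s/2}=\exp\Big(o(m)+\sum_s\big(e_s-\varepsilon(r+1)m\big)\Big). \]
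The sum of these quantities over the patterns with $\sum_se_s<0$ tends to $0$.
\end{proof}

\subsection{The isoperimetric inequality}
Fix a bijection as in Lemma \ref{lem:count}. Let $\Sigma$ be a sphere, a disc or an annulus, with a map to $X_2$ that sends $\partial\Sigma$ to $X$. After a homotopy relative to the boundary, $\Sigma$ contains disjoint discs, called \emph{faces}, each of which is mapped onto a new $2$-cell by the characteristic map, and the rest of $\Sigma$ is mapped to $X_1$. Each face has an index and an orientation.

\begin{lem}\label{lem:faces}
Suppose that $\partial\Sigma$ is divided into $p$ sides, each of which is a letter of $S$ or a geodesic word for an element of $H$. Then the map is homotopic, relative to the boundary, to one with at most $\eta p$ faces, where $\eta=O(m^{-1/2})$.
\end{lem}
\begin{proof}
Let the number $k$ of faces be minimal in the homotopy class. Then there is no \emph{cancelling pair}: two faces with the same index and opposite orientations, whose corresponding boundary points are joined by an arc that is null-homotopic in $X_1$.

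We may assume that the preimage of the midpoints of the new edges consists of circles and of arcs between faces. We call these arcs \emph{strings}. Each face meets one string of each level. A string of level $t$ joins oppositely oriented faces whose indices agree in the coordinates $0$ and $t$. These indices are different, since there is no cancelling pair.

Remove the faces, and cut along the strings and circles. Consider the pieces that are mapped to $X$ once the half-edges are collapsed. Their boundaries carry at most $k+p$ sides in total, namely the words $a(i)$ on the faces and the sides of $\partial\Sigma$. A boundary component without a side is mapped to the base point. Cap off such components, apply Lemma \ref{lem:bands}, and push the bands off the caps. We obtain $O(k+p)$ disjoint bands that cover all but $O(k+p)$ edges of these sides.

Call two faces adjacent if a string or a band joins them. This defines a planar graph. By Fact \ref{fact:LT}, we can discard a set $\mathcal Z$ of at most $C_0k/\sqrt K$ faces so that the components formed by the remaining, \emph{kept}, faces have size at most $K$.

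In each component, list the distinct indices as $i^1,\dots,i^n$, with multiplicities $\mu_1\geq\dots\geq\mu_n$. Lemma \ref{lem:count} applies to every initial part of the list, so summation by parts gives $\sum_s\mu_s^{3/4}e_s\geq0$. A face $\Phi$ with index $i^s$ inherits the types of its coordinates and cells, and the numbers $\kappa(\Phi)=\kappa_s$ and $\chi(\Phi)=\chi_s$. Give it the weight $\omega(\Phi)=\mu_s^{-1/4}\in[K^{-1/4},1]$. Later indices have weights at least as large as earlier ones. Summing over all components, we get
\begin{equation}\label{eq:sum}
0\leq\frac m2\sum_{\Phi}\omega(\Phi)\kappa(\Phi)+\frac{hb}2\sum_{\Phi}\omega(\Phi)\chi(\Phi)+2\varepsilon(r+1)mk,
\end{equation}
where $\Phi$ runs over the kept faces. We now bound the two sums from above.

\medskip
\emph{The coordinates $1,\dots,r$.} If a string of level $t$ joins two kept faces, the coordinate $t$ of the later index is old. The two ends of the string therefore contribute at most $0$ to the first sum. At most $r|\mathcal Z|$ strings end in $\mathcal Z$, so these coordinates contribute at most $r|\mathcal Z|$.

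\medskip
\emph{The coordinate $0$.} Fix a component and a class occurring in it. Let $\nu_1\geq\nu_2\geq\cdots$ be the multiplicities of the indices of this class in the component, and let $x$ be the number of the corresponding faces that are joined to $\mathcal Z$ by a string. Put $P=\nu_1^{3/4}$ and $Q=\sum_{s\geq2}\nu_s^{3/4}$. These faces have total weight $P+Q$, and their coordinates $0$ contribute $P-Q$. We claim that
\begin{equation}\label{eq:class}
2P\leq Q+2x.
\end{equation}
If there is only one index, then $x=\nu_1$ and this is clear. Otherwise, choose a level $t$ at which the first two indices differ. The string of level $t$ issuing from a face with one of these two indices leads to a face with neither of them, and distinct faces lead to distinct faces. Hence $\sum_{s\geq3}\nu_s\geq\nu_1+\nu_2-x$, and so
\[ Q+x\geq\nu_2^{-1/4}(\nu_1+2\nu_2)\geq2\nu_1^{3/4}. \]
The last step uses $1+2u\geq4(2u/27)^{1/4}\geq2u^{1/4}$, which follows from the inequality of means. This proves \eqref{eq:class}, which can be rewritten as $P-Q\leq-\frac13(P+Q)+\frac43x$. Summing over classes and components, and adding the other coordinates, we obtain
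\begin{equation}\label{eq:kappa}
\sum_\Phi\omega(\Phi)\kappa(\Phi)\leq-\tfrac13K^{-1/4}(k-|\mathcal Z|)+\tfrac73r|\mathcal Z|.
\end{equation}

\medskip
\emph{The cells.} Only $O(k+p)$ cells of kept faces are not contained in a segment of a band. Bands leading to $\mathcal Z$ contain at most $L|\mathcal Z|/b$ such cells. A band leading to a one-letter side of $\partial\Sigma$ contains no cell. A band leading to any other side of $\partial\Sigma$ contains no new cell, because $H$ is quasiconvex.

We claim that each band with both segments on kept faces contributes at most $O(1)$ to the second sum. Let its segments have length $l$, so that each contains $l/b+O(1)$ cells. If the two indices differ, all cells of the segment with the later index are old, and the claim follows. Otherwise the weights are equal, and both segments are subwords of the same word $a$. It suffices to find $l/b-O(1)$ old cells in the two segments together.

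If the two orientations agree, which includes the case of a single face, the band matches the position $x$ of $a$ with the position $c-x$, for some $c$. Every cell of either segment lying beyond $c/2$ is old, and there are $l/b-O(1)$ such cells.

If the orientations are opposite, the band matches $x$ with $x+\sigma$, for some $\sigma$. If $|\sigma|\geq b$, every cell of the segment lying further along $a$ is old. So let $|\sigma|<b$. Follow $a$ along one face, cross the band, and return along $a$ on the other face. This path represents an element $g\in G$, and $g\neq1$ because there is no cancelling pair. View $a$ as a geodesic starting at $1$ in the Cayley graph. Then $g$ moves every vertex of a segment by at most $b+D$.

Let $\gamma$ be a geodesic line joining the fixed points of $g$ at infinity. The stable translation lengths of non-trivial elements of $G$ are bounded away from $0$. So the segment is within distance $O(b)$ of $\gamma$, and hence, apart from its first and last $O(b)$ edges, within distance $O(1)$ of $\gamma$. Some power of $g$ has stable translation length between $2b$ and $4b$ and moves points backwards along the segment. It maps every cell of the segment, with $O(1)$ exceptions, to within distance $O(1)$ of an earlier subword of $a$. So these cells are old, provided that $D'$ is large enough. This proves the claim, and therefore
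\begin{equation}\label{eq:chi}
\sum_\Phi\omega(\Phi)\chi(\Phi)\leq L|\mathcal Z|/b+O(k+p).
\end{equation}

Substitute \eqref{eq:kappa} and \eqref{eq:chi} in \eqref{eq:sum}, and divide by $m$. Since $hL/2=(r+1)m$, we get
\[ \tfrac16K^{-1/4}k\leq3(r+1)|\mathcal Z|+2\varepsilon(r+1)k+O(m^{-1/2})(k+p). \]
By \eqref{eq:K}, this gives $\frac1{12}K^{-1/4}k\leq O(m^{-1/2})(k+p)$, and the lemma follows for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Choose $R\geq D$ such that $F\subseteq B_R$ and geodesics between points of $H$ stay within distance $R$ of $H$. Take $M$ so large that $\eta(4R+2)<1$. By Lemma \ref{lem:faces}, every map as above with $p\leq4R+2$ can be homotoped into $X_1$ relative to the boundary.

Applying this to spheres, we get $\pi_2(X_2)=0$. So $X_2$ is aspherical and $G\to G'$ is two-dimensional. Applying it to discs, we see that $G\to G'$ is injective on $B_RHB_R$. In particular, the image of $H$ is proper, and $G'$ is a non-trivial torsion-free Kazhdan group. Applying it to annuli, we see that any element of $G'$ conjugating one non-trivial element of $H$ to another lifts to an element of $G_1$ that does the same. As $H$ is malnormal in $G_1$, it is malnormal in $G'$.

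Next we show that $G'$ is hyperbolic. From now on $M$ is fixed, and constants may depend on it. Every generator of $G_1$ equals a word in $S$ in $G'$. So, by Lemma \ref{lem:faces}, a word $w$ of length $n$ that is trivial in $G'$ equals, in $G_1$, a product of $O(n)$ factors $u_t\rho_tu_t^{-1}$, where each $\rho_t^{\pm1}$ is a new relator. Let $x_t$ be the partial products, with $x_0=1$. The group $G_1$ is hyperbolic; take its chains $q$ from Fact \ref{fact:Mineyev}. Form the $1$-cycle in its Cayley graph that, for each $t$, consists of $q(x_{t-1},x_{t-1}u_t)$, the path $\rho_t$, and $q(x_tu_t,x_t)$, and that finally returns along $w$. This is a polygon with $O(n)$ vertices, hence a sum of $O(n)$ cycles of bounded norm. It therefore bounds a rational chain of norm $O(n)$. In the Cayley complex of $G'$, the two chains $q$ belonging to each $t$ cancel, since $x_t$ maps to $1$, and each $\rho_t$ bounds a $2$-cell. Thus $w$ has a rational filling of norm $O(n)$, and $G'$ is hyperbolic by Fact \ref{fact:Mineyev}.

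Finally, suppose that $g\in H$ is represented in $G'$ by a word of length $n$ in $S$. Take a disc whose boundary consists of these $n$ letters and of one side $\sigma$, a geodesic word for $g$ in $G$. We may assume that it has $O(n)$ faces. As in the proof of Lemma \ref{lem:faces}, all but $O(n)$ edges of $\sigma$ lie in $O(n)$ bands. A band from $\sigma$ to a face or to a letter has bounded length. If a band has both segments on $\sigma$, the shortest subword of $\sigma$ containing them lies in $B_RHB_R$ and equals an element of $B_D$ in $G'$. It then equals this element in $G$, so its length is at most $D$. Hence $|g|_S=O(n)$ in $G$. So $H$ is undistorted in $G'$, and therefore quasiconvex.
\end{proof}

\section{Domination of representations}

In this section we show that any finitely many of the inequalities expressing domination by $G/H$ can be enforced in a quotient, and that domination is transitive.

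\subsection{Enforcing inequalities}
We first find a word metric for which Theorem \ref{thm:random} applies to the powers of a given element.

\begin{lem}\label{lem:metric}
Let $G$ be admissible with a finite symmetric generating set $S_0$, let $H$ be peripheral, and let $\varepsilon>0$. Let $Y\neq0$ be a non-negative symmetric element of $\Com[G]$ with $\|Y\|_{G/H}<1/2$, and put $A=\max\{\log(1/Y(g)):Y(g)\neq0\}$. There are a generating set $S\supseteq S_0$ and $h,C>0$ such that \eqref{eq:growth} holds and:
\begin{enumerate}
\item $|B_n|\geq e^{(1-\varepsilon)hn}$ for all large $n$;
\item $Y^k(g)\leq Ce^{-(1-\varepsilon)h|g|_S/2}$ for all $k$ and $g$;
\item $h|g|_S\leq3Ak+h$ whenever $Y^k(g)\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
There is a non-abelian free subgroup of $G$ acting freely on $G/H$. For $H=1$ this is standard. Otherwise $G$ acts non-elementarily on its Cayley graph coned off over $H$ \cite[Lemma 5.12]{Os2}, and we take a Schottky subgroup for that action. Let $T$ consist of a basis of a subgroup of large finite rank in this free group, together with the inverses. By Kesten's theorem, $\|1_T\|_{G/H}\leq2\sqrt{|T|}$. So, for small $c>0$,
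\[ Z=Y+\frac{1_T}{8\sqrt{|T|}}+c1_{S_0}\qquad\text{satisfies}\qquad\|Z\|_{G/H}<1. \]
Put $U=\sum_{k\geq0}Z^k$. This is a positive definite function in $\ell^2(G)$, and
\[ \sum_{g\in H}U(g)=\langle(1-\lambda_{G/H}(Z))^{-1}\delta_H,\delta_H\rangle<\infty. \]
Let $d(g)=\log(U(1)/U(g))\geq0$. Decomposing paths at their first visit to $g$, we see that $d$ is subadditive and that $d(g)\leq\log(1/Z(g))$. For large $t$, put
\[ S=\{g:d(g)\leq t\},\qquad h=2t+\log\sum_ge^{-2d(g)}. \]
Then $|S|\leq e^h$. Cut an $S_0$-geodesic word for $g$ greedily into subwords representing elements of $S$. All but the last have $d\geq t-O(1)$. By Fact \ref{fact:Ancona}, there is $C_1$, independent of $t$, such that
\[ (t-C_1)(|g|_S-1)\leq d(g)\leq t|g|_S. \]
In particular, $|H\cap B_n|\leq e^{tn}\sum_{g\in H}e^{-d(g)}$, which gives \eqref{eq:growth}.

Note that $(t-C_1)/h\to1/2$ as $t\to\infty$. For large $t$, (2) now follows from $Y^k\leq U$, and (3) follows because $d\leq Ak$ on the support of $Y^k$. For (1), the reduced words of length $j$ in $T$ give at least $(|T|-1)^j$ elements with $d\leq j\log(8\sqrt{|T|})$. Since $\log(|T|-1)/\log(8\sqrt{|T|})\to2$, it suffices to choose first $|T|$ and then $t$ large.
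\end{proof}

\begin{thm}\label{thm:test}
Let $G$ be admissible, $H$ peripheral, and $F\subseteq G$ finite. Let $y_1,\dots,y_l\in\Com[G]$ satisfy $\|y_i\|_{G/H}<1$. There is a two-dimensional epimorphism of $G$ onto an admissible group $G'$, injective on $F\cup H$, such that the image of $H$ is peripheral and $\|\pi(y_i)\|\leq1$ for all $i$ and every representation $\pi$ of $G'$ without non-zero invariant vectors.
\end{thm}
\begin{proof}
Let $y$ be the sum of the elements $(y_i^*y_i)^t$ and their complex conjugates, where $t$ is so large that $\|y\|_{G/H}<1/4$. Then $y$ is real-valued and self-adjoint, and it suffices to arrange that $\|\pi(y)\|\leq1$. We may assume that $y\neq0$. Put $Y=2|y|$, and define $A$ as in Lemma \ref{lem:metric}. Choose $r\geq2$ with $e^{6A/(r+1)}<2$, then $\varepsilon$ by Theorem \ref{thm:random}, and then $S$ and $h$ by Lemma \ref{lem:metric}. Below, $C$ denotes constants independent of a large integer $k$.

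Put $\Delta=\sum_{s\in S_0}(1-s)$ and $f=2^ky^k\Delta$. The values of $f$ are real and sum to zero. Its support lies in $B_n$, where $n=\lfloor3Ak/h\rfloor+2$. Let $M$ be the least power of $2$ such that $N=M^{r+1}\geq e^{2hn}$. Then
\[ M\leq Ce^{6Ak/(r+1)},\qquad |f(g)|\leq CN^{\varepsilon/4}e^{-h|g|_S/2}. \]
Round the values of $N^{1/2}f$ up or down to obtain an integer-valued function $\nu$, supported in $B_n$, whose values sum to zero. We have
\[ \|\nu-N^{1/2}f\|_1\leq|B_n|\leq N^{1/2},\qquad|\nu(g)|\leq CN^{1/2+\varepsilon/4}e^{-h|g|_S/2}, \]
and hence $\|\nu\|_1\leq CN^{3/4+\varepsilon/4}<N$.

Write $\nu$ as a sum of $\|\nu\|_1$ terms $\pm g$. Complete it to a sum of exactly $N$ terms by adding pairs $g-g$, using distinct elements $g$ of the ball of radius $\lceil\log N/((1-\varepsilon)h)\rceil$. This ball has at least $N$ elements, by Lemma \ref{lem:metric}(1). On it, the right-hand side of \eqref{eq:mult} is at least $N^{\varepsilon/3}/C$. So the resulting list satisfies \eqref{eq:mult} for large $k$, and half of its signs are positive.

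Theorem \ref{thm:random} now gives a quotient $G'$ in every representation of which $\|\pi(\nu)\|\leq MN^{1/2}$, and so $\|\pi(f)\|\leq M+1$. If $\pi$ has no invariant vectors, then $\|\pi(\Delta)^{-1}\|\leq C$ by property (T) of $G$. Therefore
\[ \|\pi(y)\|^k=\|\pi(y^k)\|\leq C2^{-k}(M+1)\leq1 \]
for large $k$, by the choice of $r$.
\end{proof}

\subsection{Transitivity}
The next lemma is a form of rapid decay that holds far from the base point of $G/H$. Its proof is Haagerup's argument for the regular representation.

\begin{lem}\label{lem:RDinfty}
Let $H$ be a quasiconvex subgroup of a hyperbolic group $G$. There is $C$ such that, if $f\geq0$ is supported in $B_m$ and $\xi\in\ell^2(G/H)$ is supported on cosets at distance at least $2m+C$ from $1$, then
\[ \|\lambda_{G/H}(f)\xi\|\leq C(m+1)^2\|f\|_2\|\xi\|. \]
\end{lem}
\begin{proof}
For each coset $o$, fix a geodesic word $w_o$ from $1$ to a nearest point of $o$. Let $g\in B_m$, and let $o$ lie in the support of $\xi$. The geodesic $[1,g]$ is far from the quasiconvex set $go$, so $w_{go}$ and the translate $gw_o$ end at bounded distance from each other. Looking at the centre of the resulting thin triangle, we get a factorization
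\[ g=ucv^{-1},\qquad|c|_S\leq C_1,\qquad|u|_S+|v|_S\leq|g|_S+C_1, \]
where $u$ is a prefix of $w_{go}$ and $v$ is a prefix of $w_o$. Fix one such factorization for each pair $(g,o)$.

We may assume that $\xi\geq0$. Let $\zeta\geq0$, and split $\langle\lambda_{G/H}(f)\xi,\zeta\rangle$ into $O((m+1)^2)$ parts according to $|u|_S$, $|v|_S$ and $c$. Within one part, put $o'=v^{-1}o$, so that the term corresponding to $(g,o)$ is $f(ucv^{-1})\xi(vo')\zeta(uco')$. Each $g$ has boundedly many factorizations with the given parameters. By the Cauchy--Schwarz inequality, the terms with a given $o'$ therefore sum to at most
\[ C\|f\|_2\Big(\sum_v\xi(vo')^2\Big)^{1/2}\Big(\sum_u\zeta(uco')^2\Big)^{1/2}, \]
where $u$ and $v$ run over the values occurring with $o'$. The coset $vo'$ determines $v$, as a prefix of given length, and hence $o'$. Likewise $uco'$ determines $u$ and $o'$. So the sum over $o'$ is at most $C\|f\|_2\|\xi\|\|\zeta\|$.
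\end{proof}

\begin{prop}\label{prop:transfer}
Let $H$ be a quasiconvex subgroup of a hyperbolic group $G$, and let $E\leq H$. If a representation $\pi$ of $G$ is dominated by $G/H$, and its restriction to $H$ is dominated by $H/E$, then $\pi$ is dominated by $G/E$.
\end{prop}
\begin{proof}
Suppose not. Passing to $x^*x$ and rescaling, we find a self-adjoint $x\in\Com[G]$ and $a>0$ with $\|x\|_{G/E}=1$ and $\|\pi(x)\|>e^a$. Put $Y=|x|$, and let $B_R$, $R\geq1$, contain its support. Call a pair $(z,n)$ \emph{good} if $z$ is self-adjoint, $|z|\leq Y^n$ and $\|\pi(z)\|>e^{an}$. The pair $(x,1)$ is good. Let
\[ \beta=\inf\{\tfrac1n\log\|z\|_{G/H}:(z,n)\text{ is good}\}. \]
Since $\pi$ is dominated by $G/H$, we have $\beta\geq a>0$. Fix $\gamma\in(0,1)$ with $6R\gamma\log(|S|+1)\leq a$. We will show that $\beta\leq(1-\gamma)\beta$, which is a contradiction.

Let $(z,n)$ be good, and let $k$ be large. Put $j=\lfloor\gamma k\rfloor$ and $B=B_{3Rnj}$, so that $|B|^2\leq e^{ank}$. Let $z'$ be obtained from $z^k$ by deleting all terms in $BHB$. It is self-adjoint, and $|z'|\leq Y^{nk}$.

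The deleted part is a sum of at most $|B|^2$ elements $uwv$, where $u,v\in B$ and $w\in\Com[H]$ satisfies $|w|\leq u^{-1}Y^{nk}v^{-1}$. Compressing to $\ell^2(H/E)\subseteq\ell^2(G/E)$, we get
\[ \|\pi(w)\|\leq\|w\|_{H/E}\leq\|Y^{nk}\|_{G/E}\leq1. \]
Thus $\|\pi(z')\|\geq\|\pi(z)\|^k-e^{ank}$, and $(z',nk)$ is good for large $k$.

Let $Q$ be the projection of $\ell^2(G/H)$ onto the span of the cosets that do not meet $B$. By the definition of $z'$, we have $(1-Q)\lambda_{G/H}(|z'|)(1-Q)=0$. Since $|z'|$ is symmetric and $|z'|\leq|z|^{k-j}Y^{nj}$, it follows that
\[ \|z'\|_{G/H}\leq2\|\lambda_{G/H}(|z'|)Q\|\leq2\|z\|_{G/H}^{k-j}\,\|\lambda_{G/H}(Y^{nj})Q\|. \]
Now $\|Y^{nj}\|_2\leq\|Y\|_{G/1}^{nj}\leq1$, so by Lemma \ref{lem:RDinfty} the last factor is $O(k^2)$. Letting $k\to\infty$, we get $\beta\leq(1-\gamma)\frac1n\log\|z\|_{G/H}$. It remains to take the infimum over the good pairs.
\end{proof}

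\section{Generic unitary representations}

\subsection{Towers}
We now apply the two previous results to a chain of subgroups.

\begin{defin}
A \emph{tower} of height $n$ is a chain $1=H_0<H_1<\dots<H_n$ such that, for $j\geq1$, the group $H_j$ is admissible and $H_{j-1}$ is peripheral in it. A \emph{quotient tower} is a tower of the same height formed by the images of the $H_j$ under an epimorphism defined on $H_n$.
\end{defin}

Each $H_j$ is malnormal in $H_n$. We put $p_0=1$, $p_j=p_{H_j}$, and $q_j=p_j-p_{j+1}$ for $1\leq j<n$. A \emph{test} is a pair $(j,y)$ with $1\leq j\leq n$, $y\in\Com[H_j]$ and $\|y\|_{H_j/H_{j-1}}<1$. A representation $\pi$ of $H_n$ \emph{passes} this test if $\|\pi(y(1-p_j))\|\leq1$.

\begin{lem}\label{lem:tests}
Given finitely many tests and a finite $F\subseteq H_n$, there is a quotient tower, with quotient map injective on $F$, all of whose representations pass these tests.
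\end{lem}
\begin{proof}
We treat the tests with $j=n,n-1,\dots,1$, in this order. At step $j$, apply Theorem \ref{thm:test} to $H_j$ and $H_{j-1}$. Then extend the resulting epimorphism successively to $H_{j+1},\dots,H_n$ by Lemma \ref{lem:filling}. The finite sets on which these maps have to be injective are chosen beforehand, from the top down, starting with the image of $F$. This step does not change $H_{j-1}$ or its subgroups, so the remaining tests are still tests. Tests already treated continue to be passed in the quotient.
\end{proof}

\begin{lem}\label{lem:tame}
Let $\pi$ be an irreducible representation of $G=H_n$ that passes all tests. Then either $\pi\cong\lambda_{G/H_k}$ for some $1\leq k\leq n$, or $\pi$ is tempered and $\pi(p_1)=0$.
\end{lem}
\begin{proof}
Let $k$ be maximal with $\pi(p_k)\neq0$. If $k=n$, then $\pi$ is trivial. Otherwise, for each $j>k$ the restriction of $\pi$ to $H_j$ is dominated by $H_j/H_{j-1}$. By Proposition \ref{prop:transfer} and induction, $\pi$ is dominated by $G/H_k$. If $k=0$, we are done by Fact \ref{fact:RD}.

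Let $k\geq1$, and let $\mu$ be a finitely supported probability measure with $\mu^t\to p_k$. For $g\notin H_k$, the elements $\mu^tg\mu^t$ are non-negative. So domination and Fact \ref{fact:malnormal} give
\[ \|\pi(p_kgp_k)\|\leq\|\lambda_{G/H_k}(p_kgp_k)\|=0. \]
Thus the matrix coefficient of an $H_k$-fixed unit vector is the indicator function of $H_k$, and $\pi\cong\lambda_{G/H_k}$.
\end{proof}

\begin{prop}\label{prop:step}
Given a tower with top group $G$, an element $x\in\Com[G]$, a finite $F\subseteq G$ and $\delta>0$, there is a quotient tower, with quotient map injective on $F$, such that every representation $\pi$ of it satisfies:
\begin{enumerate}
\item if $\pi(p_1)=0$, then $\|\pi(x)\|\leq\|\lambda_G(x)\|+\delta$;
\item $\|\pi(q_jgq_j)\|\leq\delta$ for all $1\leq j<n$ and $g\in F\setminus H_j$.
\end{enumerate}
\end{prop}
\begin{proof}
For a finite set of tests, consider the supremum of $\|\pi(\cdot)\|$ over the representations of $G$ that pass them. As the set grows, these C*-seminorms on $C^*(G)$ decrease to a C*-seminorm. Every representation of the corresponding quotient algebra passes all tests. By Lemma \ref{lem:tame} and Fact \ref{fact:malnormal}, $q_jgq_j$ vanishes in every irreducible one when $g\notin H_j$. So finitely many tests imply (2). Now run the same argument using only representations with $\pi(p_1)=0$. The irreducible representations of the limit quotient are then tempered, so finitely many tests imply (1). Apply Lemma \ref{lem:tests}.
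\end{proof}

\subsection{The limit group}
We can now prove the main result. When $n=\infty$, the index $j$ runs over all positive integers.

\begin{thm}\label{thm:main}
For every $n\in\{2,3,\dots,\infty\}$ there is a countable torsion-free group $\Gamma$ that is the union of a strictly increasing chain of infinite malnormal Kazhdan subgroups $H_j$, $1\leq j\leq n$, such that:
\begin{enumerate}
\item every irreducible representation of $\Gamma$ is trivial, tempered, or equivalent to some $\lambda_{\Gamma/H_j}$;
\item the representations $\lambda_{\Gamma/H_j}$ are the isolated points of $\hat\Gamma$, and they are dense in $\hat\Gamma$;
\item the representation $\sigma=\bigoplus_j\lambda_{\Gamma/H_j}^{\oplus\infty}$ has a dense $G_\delta$ conjugacy class in $\Rep(\Gamma,U(\Hil))$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:embed}, there are towers of every finite height. Start with one of height $n$, or of height $2$ if $n=\infty$. We construct a sequence of towers with top groups $G_1\to G_2\to\cdots$. At stage $s$ we choose $x_s\in\Com[G_s]$ and a finite $F_s\subseteq G_s$, and apply Proposition \ref{prop:step} with $\delta=1/s$. If $n=\infty$, we then add one level on top by Lemma \ref{lem:embed}. The choices are made, by the usual bookkeeping, so that:
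\begin{itemize}
\item $F_s$ is mapped into $F_{s+1}$, and every element of every $G_t$ is eventually mapped into some $F_s$;
\item every element of every $\mathbb Q(i)[G_t]$ is mapped to $x_s$ for infinitely many $s$;
\item there is a unit vector $\xi_s\in\ell^2(G_s)$ with $\|\lambda_{G_s}(x_s)\xi_s\|\geq\|\lambda_{G_s}(x_s)\|-1/s$, such that $\xi_s$ and $\lambda_{G_s}(x_s)\xi_s$ are supported in $F_s$;
\item $F_1$ contains $1$ and a non-trivial element of the first level.
\end{itemize}

Let $\Gamma$ be the direct limit, and let $H_j$ be the common image of the $j$-th levels. The map $G_s\to\Gamma$ is injective on $F_s$, so $H_1\neq1$. Each $H_j$ is a Kazhdan group, being a quotient of one. A torsion element of $\Gamma$, or a failure of malnormality of $H_j$, would already appear at a finite stage. So would an equality $H_j=H_{j+1}$, because $H_{j+1}$ is finitely generated. Hence $\Gamma$ and the chain have the stated algebraic properties.

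Define $p_j,q_j\in C^*(\Gamma)$ as before, and put $q_n=p_n$ if $n$ is finite. If $x_s$ is mapped to $x\in\Com[\Gamma]$, then $\|\lambda_{G_s}(x_s)\|\leq\|\lambda_\Gamma(x)\|+1/s$ by the choice of $\xi_s$. So Proposition \ref{prop:step}(1) shows that every representation of $\Gamma$ without $H_1$-fixed vectors is tempered. Proposition \ref{prop:step}(2) gives
\begin{equation}\label{eq:minimal}
q_jgq_j=\begin{cases}q_j&\text{if }g\in H_j,\\0&\text{if }g\in\Gamma\setminus H_j.\end{cases}
\end{equation}
Consequently, in any representation $\pi$, the vectors of an orthonormal basis of the range of $\pi(q_j)$ generate pairwise orthogonal copies of $\lambda_{\Gamma/H_j}$. By Fact \ref{fact:malnormal}, $\lambda_{\Gamma/H_k}(q_j)$ has rank one if $k=j$, and is zero otherwise.

Let $\pi$ be irreducible and not tempered, so that $\pi(p_1)\neq0$. If $\pi(q_j)\neq0$ for some $j$, then $\pi\cong\lambda_{\Gamma/H_j}$. Otherwise $n=\infty$ and $\pi(p_j)=\pi(p_1)$ for all $j$, so $\pi$ is trivial. This proves (1).

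The set $\{\pi\in\hat\Gamma:\pi(q_j)\neq0\}$ is open and consists of $\lambda_{\Gamma/H_j}$ alone. Every tempered representation is weakly contained in $\lambda_{\Gamma/H_1}$, by Fact \ref{fact:malnormal}. The trivial representation is $\lambda_{\Gamma/H_n}$ if $n$ is finite, and is a limit of the $\lambda_{\Gamma/H_j}$ if $n=\infty$. So these isolated points are dense, and therefore there are no others. This proves (2).

For (3) we follow \cite[Theorem 2.5]{KLP}. Consider the set of $\pi\in\Rep(\Gamma,U(\Hil))$ such that every $\pi(q_j)$ has infinite rank and the spaces $\pi(gq_j)\Hil$, for all $g$ and $j$, span a dense subspace of $\Hil$. This set is $G_\delta$, because $\pi\mapsto\pi(a)$ is strongly continuous for every $a\in C^*(\Gamma)$. By \eqref{eq:minimal} and the observations following it, this set is exactly the conjugacy class of $\sigma$. By (2), every representation of $\Gamma$ is weakly contained in $\sigma$. As $\sigma\cong\sigma^{\oplus\infty}$, its conjugacy class is dense \cite[Proposition H.2]{Ke}.
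\end{proof}

\begin{cor}\label{cor:main}
There is an infinite finitely generated Kazhdan group with a generic unitary representation. There is also a countable group without property (T) that has a generic unitary representation. Both can be chosen so that all their finite-dimensional unitary representations are trivial.
\end{cor}
\begin{proof}
Take $n=2$ and $n=\infty$. In the second case $\Gamma$ is not finitely generated, so it does not have property (T). The representation $\lambda_{\Gamma/H_j}$ is infinite-dimensional when $H_j\neq\Gamma$, and a non-amenable group has no finite-dimensional tempered representation. So the last claim follows from Theorem \ref{thm:main}(1).
\end{proof}

\begin{rem}
The corollary contradicts the remark at the end of Section 3 of the arXiv version of \cite{DMV}. It also contradicts a sentence in the discussion of turbulence in the arXiv version of \cite{DM}, according to which the conjugation action is generically turbulent for every countable group without property (T). Both statements are derived from \cite[Theorem 2.5]{KLP}, and the derivation assumes that isolated points of the dual are finite-dimensional. Wang's theorem \cite{Wa} determines when a finite-dimensional representation is isolated, but it does not exclude other isolated points. The theorems proved in these papers are not affected.
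\end{rem}

Our construction adds infinitely many families of relations, which leaves the following open.

\begin{question}
Is there an infinite finitely presented group with a generic unitary representation?
\end{question}

\end{document}
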